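\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\bag}{\mathrm{bag}}
\newcommand{\pa}{\mathrm{par}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\dis}{\mathrm{dis}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\EX}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\view}{{\tt findView}}
\newcommand{\glob}{{\tt globalTables}}
\newcommand{\trial}{{\tt samplePayoff}}
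\newcommand{\algbox}[1]{\medskip\noindent\fbox{\begin{minipage}{0.95\textwidth}#1\end{minipage}}\medskip}

\title{Random walks beyond hyperfiniteness:\\ constant-time approximation on treewidth-fragile graph classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph class is \emph{fractionally treewidth-fragile} if, under any weighting, deleting a small fraction of the vertices leaves a graph of bounded treewidth. Planar graphs, all proper minor-closed families, and graphs drawn with few crossings per edge have this property. Romero-Wrochna-\v{Z}ivn\'y (JACM 2023) showed that the optimum of a weighted Max-CSP on such a class can be approximated in time $n^{f(\eps)}$. For unweighted instances of bounded degree, partition oracles bring the time down to a constant. They asked whether the constant-time results for hyperfinite graphs extend to all fragile classes.

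We prove that they do for optimization. On every fragile class, the optimum of a Max-CSP of fixed arity and alphabet can be estimated to within an $\eps$ fraction of the total weight, in time independent of the number of variables, the degrees, and the weights. On minor-closed families the time is $2^{\poly(1/\eps)}$. The algorithm never computes a decomposition. We adapt the main idea of the partition oracle of Kumar-Seshadhri-Stolman (FOCS 2021), and show that short diffusions in the whole instance expose the bags of a tree decomposition of an unknown subinstance.

As consequences, every fragile class has constant-time additive approximations for Max-Cut, bisection, and the distance to $q$-colorability, and a linear-time approximation scheme for the value of a Max-CSP. We also show where the extension stops. Testing isomorphism to a fixed series-parallel graph can require $n^{\Omega(1)}$ queries.
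\end{abstract}

\section{Introduction}\label{sec:intro}

Baker's approximation schemes for planar graphs \cite{Bak94} delete a small part of the input and solve the remainder, which has bounded treewidth, by dynamic programming. Dvo\v{r}\'ak isolated the property behind this method \cite{Dvo16}.

\begin{definition}\label{def:fragile}
A graph class $\cG$ is \emph{fractionally treewidth-fragile} (or just \emph{fragile}) if for every $\eps>0$ there is a $t$ such that the following holds. Every $G\in\cG$ has a random vertex set $Y$ that contains each vertex with probability at most $\eps$, and such that $G-Y$ always has treewidth at most $t$.
\end{definition}

Fragile classes include all proper minor-closed families \cite{DDO04}, graphs drawn with a bounded number of crossings per edge \cite{DEW17}, and bounded degree classes with strongly sublinear separators \cite{Dvo16}.

When degrees are bounded, a fragile class is \emph{hyperfinite}: removing $\eps n$ edges leaves components of constant size. A \emph{partition oracle} \cite{HKNO09} finds the component of any given vertex in constant time. One can then estimate Max-Cut and many other parameters by sampling a few components, and one can even test every graph property \cite{NS13}.

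This approach needs the degree bound. A star has no partition into small components that cuts few edges. For problems that count vertices, one can discard the few vertices of high degree. For Max-Cut this is not an option, since those vertices may touch every edge. The natural general setting for such problems is weighted constraint satisfaction.

\begin{definition}\label{def:csp}
A \emph{Max-CSP instance} of arity $r$ has variables taking values in $[q]$, where $q\ge2$. Each constraint $c$ has a nonempty scope $S_c$ of at most $r$ variables, a weight $w_c>0$, and a payoff $f_c:[q]^{S_c}\to[0,1]$. The weights sum to $1$, and
\[ \opt=\max_x\sum_c w_cf_c(x). \]
The \emph{constraint graph} joins two variables if they share a scope.

An algorithm with \emph{sampling access} can draw a constraint with probability $w_c$. Given a variable, it can draw a constraint containing that variable, with probability proportional to weight. It sees the name, scope, and payoff of each constraint drawn.
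\end{definition}

This is the weighted form of the random neighbor model \cite{CMOS19}, with random edges as starting points. We charge unit time for queries, operations on names, and operations on real numbers.

Romero-Wrochna-\v{Z}ivn\'y (RWZ) proved that a constant level of the Sherali-Adams hierarchy approximates $\opt$ on every fragile class \cite{RWZ23}. This takes time $n^{f(\eps)}$ and needs no algorithm for finding the set $Y$. They pointed out that dense graphs and hyperfinite graphs can be handled from samples of constant size. Among their open questions is whether the constant-time approximation and testing results for hyperfinite graphs extend to fragile classes.

Our main theorem gives a positive answer for every Max-CSP.

\begin{theorem}\label{thm:main}
Fix a fragile class $\cG$, and $q,r,\eps$. There is a constant-time algorithm that, given sampling access to an instance whose constraint graph is in $\cG$, outputs $\opt\pm\eps$ with probability at least $2/3$. If $\cG$ is a proper minor-closed family, the running time is $2^{\poly(r\eps^{-1}\log q)}$.
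\end{theorem}

We derive it from a statement that needs no promise on the input. The \emph{height} of a rooted forest is the largest number of vertices on a root-to-leaf path, and a \emph{chain} is a subset of such a path. A graph has \emph{treedepth} at most $k$ if some forest of height at most $k$ on its vertices makes every edge a chain. Let $\dist_k$ be the least weight of constraints whose deletion leaves a constraint graph of treedepth at most $k$.

\begin{theorem}\label{thm:robust}
There is an algorithm that, given $q,r,k,\eps$ and sampling access to any instance, runs in time $2^{\poly(kr\eps^{-1}\log q)}$ and outputs a number $Z$. With probability at least $3/4$,
\[ \opt-\eps\le Z\le \opt+\dist_k+\eps. \]
\end{theorem}

It is essential that the coefficient of $\dist_k$ does not grow with $k$, since fragility puts no bound on the $k$ needed to make $\dist_k$ small. Like the algorithm of RWZ, ours returns a value and not an assignment. RWZ also treat the more general \emph{pliable} classes, about which we make no claim.

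\subsection{Consequences}\label{sec:conseq}

Consider first an unweighted graph on the vertex set $[n]$, accessed through degree and neighbor queries. The \emph{statistics} of a partition $V_1,\dots,V_q$ is the vector of all $|V_i|/n$ and all $|E(V_i,V_j)|/n$ with $i\le j$. The next theorem is an analogue of the partition theorem of Goldreich-Goldwasser-Ron for dense graphs \cite{GGR98}. All Hausdorff distances are in the $\ell_\infty$ norm.

\begin{theorem}\label{thm:graphs}
Fix a fragile class $\cG$, and $q,\eps$. There is a constant-time algorithm that, given $G\in\cG$, outputs a finite set of vectors. With probability at least $2/3$, this set is within Hausdorff distance $\eps$ of the set of statistics of all $q$-partitions of $G$.

In particular, Max-Cut, the distance to $q$-colorability, and the minimum and maximum bisection can be estimated to within $\eps n$ in constant time.
\end{theorem}

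When the input is given explicitly, we remove $\eps$ from the exponent in the running time of RWZ.

\begin{corollary}\label{cor:linear}
Fix a fragile class $\cG$, and $q,r$. For an instance of size $n$ with constraint graph in $\cG$, a $(1\pm\eps)$-approximation of $\opt$ can be computed with probability at least $2/3$ in time $O(n)+f(\eps)\log n$.
\end{corollary}

A constant number of samples even suffices for infinitely many problems at once. For a weighted digraph $G$ and a matrix $C\in[0,1]^{q\times q}$, let $\opt(G,C)$ be the maximum of $\sum_{(u,v)}w_{uv}C(x_u,x_v)$ over assignments $x$.

\begin{theorem}\label{thm:sketch}
Fix a fragile class $\cG$ and $\eps>0$. Let $G$ be a digraph of total weight $1$ whose underlying graph is in $\cG$. Given sampling access to $G$, one can compute in constant time a weighted digraph $H$ such that, with probability at least $2/3$, $|\opt(G,C)-\opt(H,C)|\le\eps$ holds for all $q$ and all $C$ simultaneously.
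\end{theorem}

One may hope that the Newman-Sohler theorem, that every property of hyperfinite graphs is testable, extends as well. For forests \cite{KY14} and outerplanar graphs \cite{BKN16} of unbounded degree, it holds with $\poly(\log n)$ queries. We show that no such bound holds for planar graphs, so this part of the question has a negative answer.

\begin{theorem}\label{thm:iso}
For infinitely many $n$, there is an $n$-vertex series-parallel graph $G_0$ with the following property. It takes $n^{\Omega(1)}$ degree, neighbor, and adjacency queries to distinguish graphs isomorphic to $G_0$ from series-parallel graphs that need at least $n/64$ edge modifications to become isomorphic to $G_0$.
\end{theorem}

\subsection{Related work}\label{sec:related}

Hassidim-Kelner-Nguyen-Onak introduced partition oracles \cite{HKNO09}. On bounded degree minor-closed families, Levi-Ron made their running time quasipolynomial \cite{LR15}, and Kumar-Seshadhri-Stolman (KSS) made it polynomial \cite{KSS21}. The reduction from unbounded to bounded degree for problems such as vertex cover and dominating set appears in \cite{HKNO09,EHNO11}.

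Czumaj-Monemizadeh-Onak-Sohler showed that bipartiteness of arbitrary planar graphs is testable in constant time \cite{CMOS19}. This was extended to subgraph-freeness by Czumaj-Sohler \cite{CS19}, and to all monotone properties of minor-closed families by Esperet-Norin \cite{EN22}, whose proof passes to a subgraph of bounded treedepth. More recent work includes \cite{LLNR26,PY26}. These testers separate distance zero from distance $\eps$, and do not estimate the distance. We know of no published constant-time additive approximation of Max-Cut, even for planar graphs of unbounded degree. Our pruning argument is related to one in \cite{CMOS19}, which thins a subgraph until a random walk in the full graph is likely to follow it.

For dense instances, constant-time approximation of Max-CSPs is classical \cite{GGR98,AFKK03}. For bounded degree instances, Yoshida showed how to evaluate the basic LP relaxation in constant time \cite{Yos11}. Our relaxation is a local fragment of the Sherali-Adams hierarchy. That hierarchy is exact on bounded treewidth \cite{BO04}, and was applied to fragile classes in \cite{RWZ23,MWZ23}. We solve our relaxation by multiplicative weights \cite{FS99} with sampled feedback, as in \cite{GK95}, and simulate the solver locally in the manner of Parnas-Ron \cite{PR07}.

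\section{Main Ideas}\label{sec:ideas}

We start from the central insight of KSS. Their algorithm has to find cuts inside the set of vertices that are not yet clustered, and a local procedure does not know this set. They run every diffusion in the \emph{whole} graph, and prove that it still detects the structure of the unknown subset. The rest of their design supports this choice. Truncation keeps each diffusion small, reversibility lets a vertex find the sources whose diffusions reach it, and the global parameters are frozen within phases. We use each of these ingredients, with a different unknown structure.

\medskip
{\bf Finding bags by diffusion.} After deleting weight $\dist_k$, the instance is organized along a forest of height $k$. Its components can be enormous, so there is no hope of listing one. But the forest gives a tree decomposition in which each vertex $v$ has a \emph{bag} consisting of $v$ and a few ancestors. We would like a short walk from $v$, which ignores the deletion, to hit every member of this bag with constant probability.

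For an arbitrary forest this is false. We repair it with one pruning rule. Whenever a cheap cut inside the subtree of $v$ separates $v$ from an ancestor, we delete that cut. Each cut is charged to the volume of the subtree, and each pair is charged at most once. When no cheap cut remains, there is a large flow from $v$ to each member of its bag, and a random walk follows this flow with constant probability. So the support of a truncated diffusion from $v$ contains the bag of $v$.

\medskip
{\bf Avoiding a choice of decomposition.} Each vertex now has constantly many candidates for its bag. We do not know how to choose among them consistently, and we do not try. Each vertex keeps a distribution on assignments for \emph{every} candidate, and pays a penalty when these distributions disagree with those of the vertices it sees. An optimal assignment pays no penalty. Conversely, a small penalty means that the distributions nearly agree along the hidden decomposition, so they can be glued into one assignment. The gluing takes place only in the analysis.

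\medskip
{\bf Hearing from many neighbors.} A hub may be seen by an unbounded number of vertices, and it must respond to all of them. By reversibility, walks started at the hub sample these vertices with the correct weights. A constant number of walks gives an unbiased estimate of their combined effect, which is all that multiplicative weights needs.

\medskip
{\bf Concentrating the penalty through phases.} There are exponentially many comparisons that a vertex could make, and only one of them matters. Penalizing them all equally would need exponentially many rounds, and a doubly exponential local simulation. So each vertex also \emph{learns} a distribution over its comparisons. This distribution is fixed during a phase, and is then shifted toward the comparisons that showed disagreement. The number of phases is logarithmic in the number of comparisons.

\subsection{Outline of sections}

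Section~\ref{sec:alg} describes a global procedure and its local implementation. Section~\ref{sec:analysis} proves Theorem~\ref{thm:robust}, assuming Theorem~\ref{thm:visible}, which says that diffusions see a tree decomposition. That theorem is proved in Section~\ref{sec:diffusion}. Section~\ref{sec:appl} derives Theorem~\ref{thm:main} and its consequences. Section~\ref{sec:iso}, which is independent of the rest, proves Theorem~\ref{thm:iso}.

\section{The global procedure and its local implementation}\label{sec:alg}

Fix $q,r,k$ and $\eps\in(0,1)$. We will obtain error $6\eps$ and rescale at the end. The parameters are as follows.
\begin{compactitem}
\item $h=\max(k,r)+1$: Maximum bag size.
\item $\delta=\eps/(2rh^2)$: Pruning threshold.
\item $\ell=\lceil 2/\delta\rceil$: Longest walk.
\item $\rho=e^{-\ell}/(2\ell)$: Visibility threshold.
\item $M=\lceil 64r/(\eps\delta\rho^3)\rceil$: Number of walks per diffusion.
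\item $J=\lceil(2/\rho+r+2)^h\rceil$: Bound on the number of tables per node.
\item $\Lambda=2/(\eps\delta)$: Penalty multiplier.
\item $R=\lceil(12r\Lambda)^2\ln(2J^3)\rceil$: Number of phases.
\item $T=\lceil(132r\Lambda/\eps)^2\ln(2q^h)\rceil$: Number of rounds per phase.
\item $N=\lceil(4TJ/\rho)^2\rceil$: Number of walks per node and round.
\end{compactitem}
Note that $R,T,\log M,\log J,\log N$ are all $\poly(kr\eps^{-1}\log q)$.

\subsection{Truncated diffusions and views}

The \emph{nodes} are the constraints and the variables that occur in them. The \emph{incidence graph} $B$ joins each constraint $c$ to each variable of $S_c$ by an edge of weight $w_c$. Let $w(u,v)$ denote edge weights and $d(v)$ the weighted degree in $B$. For a set $D$ of nodes, put $d(D)=\sum_{v\in D}d(v)$. We have $\sum_v d(v)\le 2r$.

Sampling access lets us simulate the random walk $P(u,v)=w(u,v)/d(u)$. From now on, a \emph{walk} has a uniformly random length in $[\ell]$. Its endpoint is distributed according to $K=\ell^{-1}\sum_{t=1}^{\ell}P^t$, and
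\begin{equation}\label{eq:rev}
d(u)K(u,v)=d(v)K(v,u).
\end{equation}
Since degrees are unbounded, we estimate the diffusion by sampling before we truncate it.

\algbox{\view$(v)$
\begin{compactenum}
\item Run $M$ independent walks from $v$. Let $\hK(v,a)$ be the fraction that end at $a$.
\item Let $A(v)=\{a:\hK(v,a)\ge\rho/2\}$. These are the \emph{targets} of $v$.
\item The \emph{view} $U(v)$ is $A(v)\cup\{v\}$, together with $S_v$ if $v$ is a constraint.
\end{compactenum}}

There are at most $2/\rho$ targets. For a target $a$, put $\sigma(v,a)=K(v,a)/\hK(v,a)$. Let $\sigma(v)$ be the largest of these ratios, or $0$ if there are no targets. Call $v$ \emph{accurate} if $|\hK(v,a)-K(v,a)|\le\rho/4$ for all $a$.

\begin{claim}\label{clm:view}
The following hold for every node $v$.
\begin{compactenum}[(i)]
\item The node $v$ is accurate with probability at least $1-\eps\delta\rho/(4r)$.
\item If $v$ is accurate, then every $a$ with $K(v,a)\ge\rho$ is a target, and $\sigma(v,a)\in[1/2,3/2]$ for every target $a$.
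\item $\EX[\sigma(v)]\le2$.
\end{compactenum}
\end{claim}

\begin{proof}
The expectation of $\sum_a(\hK(v,a)-K(v,a))^2$ is at most $\sum_aK(v,a)/M=1/M$. By Markov's inequality, $v$ is inaccurate with probability at most $16/(\rho^2M)$, which gives (i). Part (ii) is immediate from the definitions. Since $\sigma(v)\le2/\rho$ always holds, $\EX[\sigma(v)]\le 3/2+\eps\delta/(2r)\le2$.
\end{proof}

\subsection{Tables, tests, and learners}

We assign values in $[q]$ to all nodes. The values of constraint nodes are dummies, and no payoff depends on them.

\begin{definition}
A \emph{table} of $v$ is a pair $(v,S)$ with $S\subseteq U(v)$ and $|S|\le h$. The \emph{main table} of a constraint $c$ is $(c,S_c\cup\{c\})$. A \emph{filling} $\mu$ gives each table $(v,S)$ a distribution $\mu_{v,S}$ on $[q]^S$.

A \emph{test} of $v$ is a tuple $\tau=(v,S,a,S')$, where $a\in A(v)$ and both $(v,S)$ and $(a,S')$ are tables. Its \emph{disagreement} $\dis_\tau(\mu)$ is the total variation distance between the marginals of $\mu_{v,S}$ and $\mu_{a,S'}$ on $S\cap S'$.
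\end{definition}

A node has at most $J$ tables and at most $J^3$ tests. Given $\mu$, let $E_\tau\subseteq[q]^{S\cap S'}$ be the set where the first marginal exceeds the second. We also regard $E_\tau$ as an event in $[q]^S$ and in $[q]^{S'}$, so that
\[ \dis_\tau(\mu)=\mu_{v,S}(E_\tau)-\mu_{a,S'}(E_\tau). \]

Let $p$ specify, for each node that has tests, a distribution on its tests. Define
\[
\gain(\mu)=\sum_c w_c\,\EX_{\xi\sim\mu_{c,S_c\cup\{c\}}}[f_c(\xi)],
\qquad
\pen(p,\mu)=\sum_{\tau=(v,S,a,S')}d(v)\,p(\tau)\,\sigma(v,a)\,\dis_\tau(\mu).
\]
The tables will try to increase $\gain-\Lambda\cdot\pen$. To this end, let $b_{v,S}=f_v/|S_v|$ if $(v,S)$ is a main table, and $b_{v,S}=0$ otherwise. The \emph{feedback} from a node $u$ to a table $(v,S)$ is the following function on $[q]^S$:
\begin{equation}\label{eq:feedback}
G_{v,S}(u)=\sum_{\tau=(u,S',v,S)}\frac{p(\tau)}{\hK(u,v)}\,\one_{E_\tau}
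\;-\sum_{\tau=(v,S,u,S')}\frac{p(\tau)}{\hK(v,u)}\,\one_{E_\tau}.
\end{equation}
Each sum runs over all $S'$ for which the tuple is a test, and may be empty.

The size of the feedback varies greatly between tables and is not known in advance. We therefore use multiplicative weights with the standard doubling trick (see \cite{CMS07}).

\begin{fact}\label{fact:learn}
For any $m$ and horizon $T$, there is a deterministic \emph{learner} with the following behavior. In step $t\le T$, it outputs a distribution $\nu_t$ on $[m]$ and then receives a vector $g_t\in\mathbb{R}^m$. A step takes $O(m)$ time. For every distribution $\nu^*$,
\[ \sum_{t\le T}\langle g_t,\nu^*-\nu_t\rangle\le 12\sqrt{T\ln(2m)}\,\max_t\|g_t\|_\infty . \]
\end{fact}

\begin{proof}
Suppose all norms are at most $\beta$. Over at most $T$ steps, exponential weights with rate $\eta/\beta$ has regret at most $\beta(\eta^{-1}\ln m+\eta T/2)$ \cite[Theorem 2.2]{CL06}. For $\eta=\sqrt{\ln(2m)/T}$, this is at most $1.5\beta\sqrt{T\ln(2m)}$.

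Start with $\beta=0$ and the uniform distribution. Whenever $\|g_t\|_\infty>\beta$, set $\beta=2\|g_t\|_\infty$ and restart. Such a step adds at most the new $\beta$ to the regret. The values of $\beta$ at least double, so they sum to at most $4\max_t\|g_t\|_\infty$. The total regret is at most $(6\sqrt{T\ln(2m)}+4)\max_t\|g_t\|_\infty$.
\end{proof}

\subsection{The global procedure}

All nodes act in parallel, and all walks are independent.

\algbox{\glob

\smallskip
Preprocessing:
\begin{compactenum}
\item Call \view$(v)$ for every node $v$.
\item Every node that has tests starts a learner on its tests, with horizon $R$.
\end{compactenum}
\smallskip
For each phase $i=1,\dots,R$:
\begin{compactenum}
\item Let $p^i$ consist of the current outputs of the test learners.
\item Every table $(v,S)$ starts a new learner on $[q]^S$, with horizon $T$.
\item For each round $t=1,\dots,T$:
\begin{compactenum}
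\item Let the filling $\mu^{i,t}$ consist of the current outputs of the table learners.
\item Every node $v$ runs $N$ new walks, with endpoints $u_1,\dots,u_N$. It gives the learner of each of its tables $(v,S)$ the vector
\[ \widehat g_{v,S}=b_{v,S}+\frac{\Lambda}{N}\sum_{j\le N}G_{v,S}(u_j), \]
where the feedback is computed from $p^i$ and $\mu^{i,t}$.
\end{compactenum}
\item Every test learner receives the vector $\tau\mapsto T^{-1}\sum_t\dis_\tau(\mu^{i,t})$.
\end{compactenum}}

A bar will denote the average over all $RT$ pairs $(i,t)$. For example, $\overline{\gain}$ is the average of $\gain(\mu^{i,t})$, and $\overline{\pen}$ is the average of $\pen(p^i,\mu^{i,t})$.

\subsection{The local implementation}

Our estimate is the mean of independent runs of the next procedure.

\algbox{\trial
\begin{compactenum}
\item Draw a constraint $c$ with probability $w_c$, and a uniform pair $(i,t)\in[R]\times[T]$.
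\item Compute the distribution that $\mu^{i,t}$ gives to the main table of $c$, in a new run of \glob.
\item Output the expectation of $f_c$ under this distribution.
\end{compactenum}}

\begin{claim}\label{clm:local}
The output of \trial{} lies in $[0,1]$ and has mean $\EX[\overline{\gain}]$. The procedure can be implemented in time $2^{\poly(kr\eps^{-1}\log q)}$.
\end{claim}

\begin{proof}
The first statement holds because $c,i,t$ are independent of the run of \glob.

Number the rounds consecutively from $1$ to $RT$. The \emph{state} of $v$ consists of $\hK(v,\cdot)$, its view, its tests, its learners, and the disagreements accumulated in the current phase. The initial state needs calls to \view{} at $v$ and at its targets. The state after round $s$ is determined by the $N$ walks of that round and by at most $1+J+N$ states after round $s-1$. These are the states of $v$, of its targets, and of the endpoints of the walks.

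We evaluate this recursion on demand. Every view and state is stored when it is first computed, so each random choice is made only once. The result therefore has the same distribution as in the global procedure. At most $(2+J+N)^{RT+1}$ views and states are computed, and each takes time $\poly(M,J,N,q^h)$, apart from lookups. Even with lookups by linear search, the total is within the stated bound.
\end{proof}

\section{Coordination through the phases: proof of Theorem~\ref{thm:robust}}\label{sec:analysis}

The only information we need about the instance is the following theorem. It concerns the diffusion $K$ in the full graph $B$, although the decomposition it provides covers only part of the instance.

\begin{theorem}\label{thm:visible}
For every instance, there is a rooted forest on the nodes, with parent function $\pa$, and for each node $v$ a set $\sep(v)$ of variables other than $v$, with the following properties. Write $\bag(v)=\sep(v)\cup\{v\}$, and call a constraint $c$ \emph{intact} if $\sep(c)=S_c$.
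\begin{compactenum}[(i)]
\item Every bag has size at most $h$. If $v$ is a root, then $\sep(v)=\emptyset$. Otherwise, $\pa(v)\in\sep(v)\subseteq\bag(\pa(v))$.
\item The intact constraints have weight at least $1-\dist_k-\eps$.
\item $K(v,a)\ge\rho$ for every $v$ and every $a\in\sep(v)$.
\item If $v$ is not a root, the constraints in its subtree have weight at most $d(v)/\delta$.
\end{compactenum}
\end{theorem}

We prove it in Section~\ref{sec:diffusion}. For the rest of this section, fix such a forest. It does not depend on the random choices of the algorithm.

\subsection{The tables do as well as an optimal assignment}

\begin{lemma}\label{lem:lower}
$\EX[\overline{\gain}-\Lambda\cdot\overline{\pen}]\ge\opt-\eps$.
\end{lemma}

\begin{proof}
We prove the bound for each phase separately. Condition on the preprocessing and on all earlier phases. This fixes the tables, the tests, and $p=p^i$. We write $\mu^t$ for $\mu^{i,t}$, and $\widehat g^{\,t}_{v,S}$ for the vectors of round $t$.

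{\bf The feedback is unbiased.} Condition also on the rounds before $t$. This fixes $\mu^t$ and the events $E_\tau$. The mean of $\widehat g^{\,t}_{v,S}$ is then
\[ g^t_{v,S}=b_{v,S}+\Lambda\sum_uK(v,u)\,G_{v,S}(u). \]
Consider a test $\tau=(v,S,a,S')$. It contributes $-\Lambda d(v)p(\tau)\sigma(v,a)\one_{E_\tau}$ to $d(v)g^t_{v,S}$. By \eqref{eq:rev}, it contributes $\Lambda d(v)p(\tau)\sigma(v,a)\one_{E_\tau}$ to $d(a)g^t_{a,S'}$. Also, $d(c)b_{c,S}=w_cf_c$ for a main table. So for every filling $\mu'$,
\[
\sum_{(v,S)}d(v)\langle g^t_{v,S},\mu'_{v,S}\rangle
=\gain(\mu')-\Lambda\!\!\sum_{\tau=(v,S,a,S')}\!\! d(v)p(\tau)\sigma(v,a)\big(\mu'_{v,S}(E_\tau)-\mu'_{a,S'}(E_\tau)\big).
\]
For $\mu'=\mu^t$, the right side is $\gain(\mu^t)-\Lambda\cdot\pen(p,\mu^t)$. Let $\mu^*$ be the filling by point masses that comes from one optimal assignment, with arbitrary values on the constraint nodes. For $\mu'=\mu^*$, every difference vanishes and the right side is $\opt$. We subtract the two identities, take expectations, and apply Fact~\ref{fact:learn} to each table:
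\begin{align}
\sum_t\EX\big[\opt-\gain(\mu^t)+\Lambda\cdot\pen(p,\mu^t)\big]
&=\sum_{(v,S)}d(v)\,\EX\Big[\sum_t\langle\widehat g^{\,t}_{v,S},\mu^*_{v,S}-\mu^t_{v,S}\rangle\Big]\notag\\
&\le12\sqrt{T\ln(2q^h)}\sum_{(v,S)}d(v)\,\EX\big[\max_t\|\widehat g^{\,t}_{v,S}\|_\infty\big].\label{eq:regret}
\end{align}

{\bf The total feedback is small.} Let $\lambda_{v,S}(u)$ be the total of the coefficients $p(\tau)/\hK(\cdot,\cdot)$ in both sums of \eqref{eq:feedback}. This number does not change during the phase, and
\[ \|G_{v,S}(u)\|_\infty\le\lambda_{v,S}(u)\le4/\rho. \]
Put $\lambda_{v,S}=\sum_uK(v,u)\lambda_{v,S}(u)$. In one round, the average of $\lambda_{v,S}(u_j)$ over the $N$ walks has mean $\lambda_{v,S}$ and standard deviation at most $4/(\rho\sqrt N)\le1/(TJ)$. Bounding the largest of the $T$ absolute deviations by their sum gives
\[ \EX\big[\max_t\|\widehat g^{\,t}_{v,S}\|_\infty\big]\le\|b_{v,S}\|_\infty+\Lambda(\lambda_{v,S}+1/J). \]
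Multiply by $d(v)$ and sum over the tables. The terms $\|b_{v,S}\|_\infty$ contribute at most $1$, and the terms $\Lambda/J$ contribute at most $2r\Lambda$. Each test is counted at its two tables, so \eqref{eq:rev} gives
\[ \sum_{(v,S)}d(v)\lambda_{v,S}=2\sum_{\tau=(v,S,a,S')}d(v)p(\tau)\sigma(v,a)\le2\sum_vd(v)\sigma(v). \]
Now remove the conditioning. By Claim~\ref{clm:view}(iii), the last expression has mean at most $8r$. So the sum over tables in \eqref{eq:regret} has mean at most $1+10r\Lambda\le11r\Lambda$. After division by $T$, the bound in \eqref{eq:regret} becomes $132r\Lambda\sqrt{\ln(2q^h)/T}\le\eps$.
\end{proof}

\subsection{The tables do not do much better}

We first record the usual gluing argument for tree decompositions, with errors.

\begin{claim}\label{clm:glue}
For each node $v$, let $\nu_v$ be a distribution on $[q]^{\bag(v)}$. For a non-root $v$, let $\err(v)$ be the total variation distance between the marginals of $\nu_v$ and $\nu_{\pa(v)}$ on $\sep(v)$. Then
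\[ \sum_{c\ \mathrm{intact}}w_c\,\EX_{\nu_c}[f_c]\le\opt+\delta^{-1}\sum_{v\text{ non-root}}d(v)\,\err(v). \]
\end{claim}

\begin{proof}
Sample $\xi_v\sim\nu_v$ from the roots downward. Couple each $\xi_v$ with $\xi_{\pa(v)}$ so that they differ on $\sep(v)$ with probability $\err(v)$. If they differ, say that $v$ \emph{fails}. Define the assignment $x(v)=\xi_v(v)$.

Suppose no node on the path from $v$ to its root fails. By induction along this path, using $\sep(u)\subseteq\bag(\pa(u))$, the assignment $x$ agrees with $\xi_v$ on $\bag(v)$. So an intact constraint $c$ has $f_c(x)=f_c(\xi_c)$, unless it lies in the subtree of a failing node. By Theorem~\ref{thm:visible}(iv), the expected weight of the constraints in such subtrees is at most $\delta^{-1}\sum_vd(v)\err(v)$. The value of $x$ never exceeds $\opt$, and the claim follows.
\end{proof}

\begin{lemma}\label{lem:upper}
$\EX[\overline{\gain}]\le\opt+\dist_k+5\eps$.
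\end{lemma}

\begin{proof}
Call a non-root $v$ \emph{good} if $v$ and $\pa(v)$ are both accurate, and \emph{bad} otherwise. By Claim~\ref{clm:view}(ii) and Theorem~\ref{thm:visible}(iii), an accurate node $u$ has $\sep(u)\subseteq A(u)$. Hence, for a good $v$, the tuple
\[ \tau_v=(v,\bag(v),\pa(v),\bag(\pa(v))) \]
is a test of $v$.

Given a filling $\mu$, let $\nu_v=\mu_{v,\bag(v)}$ whenever this table exists, and choose $\nu_v$ arbitrarily otherwise. For an intact constraint, this is its main table, which always exists. We have $\err(v)\le\dis_{\tau_v}(\mu)$ for good $v$, and $\err(v)\le1$ for bad $v$. Apply Claim~\ref{clm:glue} and Theorem~\ref{thm:visible}(ii) to every $\mu^{i,t}$, and average:
\begin{equation}\label{eq:upper}
\overline{\gain}\le\opt+\dist_k+\eps+\delta^{-1}\sum_{v\text{ bad}}d(v)+\delta^{-1}\sum_{v\text{ good}}d(v)\,\overline{\dis_{\tau_v}}.
\end{equation}
By Claim~\ref{clm:view}(i), a node is bad with probability at most $\eps\delta/(2r)$. So the term for bad nodes has mean at most $\eps$.

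A good node does not know which of its tests is $\tau_v$, but its test learner competes with all of them. By Fact~\ref{fact:learn},
\[ \overline{\dis_{\tau_v}}\le\frac1{RT}\sum_{i,t}\ \sum_{\tau\text{ test of }v}p^i(\tau)\,\dis_\tau(\mu^{i,t})+12\sqrt{\ln(2J^3)/R}. \]
The final term is at most $1/(r\Lambda)=\eps\delta/(2r)$. Since $v$ is accurate, $\sigma(v,a)\ge1/2$ for all of its targets. Therefore, the term for good nodes in \eqref{eq:upper} is at most
\[ (2/\delta)\,\overline{\pen}+\eps=\eps\Lambda\cdot\overline{\pen}+\eps. \]
Lemma~\ref{lem:lower} and $\overline{\gain}\le1$ give $\Lambda\,\EX[\overline{\pen}]\le1+\eps\le2$. So this term has mean at most $3\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
The penalty is non-negative. By Lemmas~\ref{lem:lower} and~\ref{lem:upper}, $\EX[\overline{\gain}]$ lies between $\opt-\eps$ and $\opt+\dist_k+5\eps$. Let $Z$ be the average of $\lceil\eps^{-2}\rceil$ independent runs of \trial. By Claim~\ref{clm:local} and Chebyshev's inequality, $Z$ is within $\eps$ of $\EX[\overline{\gain}]$ with probability at least $3/4$. Claim~\ref{clm:local} also bounds the running time. Finally, replace $\eps$ by $\eps/6$.
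\end{proof}

\section{Diffusions see a tree decomposition}\label{sec:diffusion}

This section proves Theorem~\ref{thm:visible}. Throughout, $d$, $P$, and $K$ refer to the full graph $B$, even after edges have been deleted. We begin by showing that a walk follows any flow that is large compared to the volume it passes through.

\begin{lemma}\label{lem:flow}
Let $D$ be a set of nodes, $v\in D$, and $a\notin D$. Suppose there is a flow from $v$ to $a$ in $B[D\cup\{a\}]$, with the edge weights as capacities, of value $F\ge\delta\,d(D)$. Then $K(v,a)\ge\rho$.
\end{lemma}

\begin{proof}
By canceling cycles, we may assume that the flow $\varphi$ is acyclic. In particular, nothing enters $v$ or leaves $a$. Let $\varphi(x)=\sum_y\varphi(x,y)$ be the outflow of $x$, and note that $\varphi(x)\le d(x)$.

Generate a random path $\omega$ from $v$ by moving from $x$ to $y$ with probability $Q(x,y)=\varphi(x,y)/\varphi(x)$. The path is simple and ends at $a$. By induction along a topological order, it visits each $x\in D$ with probability $\varphi(x)/F$. Define
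\[ z(\omega)=\sum_{x\in\omega,\ x\ne a}\frac{d(x)}{\varphi(x)}. \]
Then $\EX[z(\omega)]\le d(D)/F\le1/\delta$. By Markov's inequality, $z(\omega)\le\ell$ with probability at least $1/2$.

Fix a path with $z(\omega)\le\ell$. Every term of $z(\omega)$ is at least $1$, so the path has at most $\ell$ edges. For each of its edges $(x,y)$,
\[ P(x,y)\ge\frac{\varphi(x,y)}{d(x)}=Q(x,y)\frac{\varphi(x)}{d(x)}\ge Q(x,y)\,e^{-d(x)/\varphi(x)}. \]
So the probability of this path under $P$ is at least $e^{-\ell}$ times its probability under $Q$. Summing over these paths, $\sum_{t=1}^{\ell}P^t(v,a)\ge e^{-\ell}/2=\ell\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:visible}]
Delete constraints of weight $\dist_k$ so that the constraint graph has treedepth at most $k$, and take a forest on the variables that witnesses this. Each remaining scope is a clique, and hence a chain. Attach each remaining constraint as a leaf below the lowest variable of its scope. Make each deleted constraint an isolated root.

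This gives a forest $F_0$ on the nodes, of height at most $h$, in which only variables have children. Let $D_v$ be the set of descendants of $v$ in $F_0$, including $v$. Let $B'$ be $B$ without the edges of the deleted constraints.

{\bf Pruning.} Repeat the following step while it applies. Suppose $a$ is a proper $F_0$-ancestor of $v$, and the two are connected in $B'[D_v\cup\{a\}]$. If some edge set of weight less than $\delta\,d(D_v)$ separates them in that graph, delete this set from $B'$.

After such a step, $v$ and $a$ stay separated in $B'[D_v\cup\{a\}]$. So each pair is used at most once. A node has fewer than $h$ proper ancestors and belongs to at most $h$ of the sets $D_v$. The total weight deleted is therefore at most
\[ \delta h\sum_vd(D_v)\le\delta h^2\cdot2r=\eps. \]

{\bf The decomposition.} For the final graph $B'$, let $\sep(v)$ be the set of proper $F_0$-ancestors $a$ of $v$ that are connected to $v$ in $B'[D_v\cup\{a\}]$. If this set is empty, $v$ is a root. Otherwise, $\pa(v)$ is its lowest member. We check the four properties.

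(i) A bag is a chain of $F_0$, so it has size at most $h$. Let $u=\pa(v)$, and let $a\in\sep(v)\setminus\{u\}$. Then $a$ is a proper $F_0$-ancestor of $u$. Both $u$ and $a$ are connected to $v$ in $B'[D_u\cup\{a\}]$, since $D_v\cup\{u\}\subseteq D_u$. Hence $a\in\sep(u)$.

(ii) Suppose a constraint $c$ keeps all its edges in $B'$. Since $D_c=\{c\}$, we get $\sep(c)=S_c$. Every edge at $c$ has weight $w_c$, so the constraints that lose an edge during pruning have total weight at most $\eps$.

(iii) Let $a\in\sep(v)$. Pruning has stopped, so every cut between $v$ and $a$ in $B'[D_v\cup\{a\}]$ has weight at least $\delta\,d(D_v)$. The max-flow min-cut theorem and Lemma~\ref{lem:flow} give $K(v,a)\ge\rho$.

(iv) Take $a=\pa(v)$ in the previous paragraph. The edges at $v$ form a cut, so $d(v)\ge\delta\,d(D_v)$. The subtree of $v$ under $\pa$ is contained in $D_v$, and $w_c\le d(c)$ for every constraint $c$.
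\end{proof}

\section{Proofs of the consequences}\label{sec:appl}

We quote two structural results. Treewidth can be replaced by treedepth in Definition~\ref{def:fragile} (see \cite{Dvo16} and \cite[Theorem 28]{DS20}). That is, for a fragile class $\cG$ there is a function $\kappa$ such that every $G\in\cG$ has a random set $Y$, containing each vertex with probability at most $\eps$, for which $G-Y$ has treedepth at most $\kappa(\eps)$. For $K_t$-minor-free graphs, one can take $\kappa(\eps)=O_t(\eps^{-(t-1)})$ \cite[Theorem 9.1]{HLMR26}. The same function $\kappa$ works for all subgraphs of members of $\cG$.

Below, we raise success probabilities by taking medians without further comment.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\kappa(\eps/(2r))$, and let $Y$ be the corresponding random set. The constraints that meet $Y$ have expected weight at most $\eps/2$, and deleting them leaves treedepth at most $k$. So $\dist_k\le\eps/2$. Apply Theorem~\ref{thm:robust} with error $\eps/2$.
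\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
Discard the constraints whose payoff is identically zero. If none remain, output $0$. Otherwise, scale each payoff to have maximum $1$, move the factor into its weight, and renormalize the weights. This changes the optimum by a known factor. A uniformly random assignment now shows $\opt\ge q^{-r}$. Prefix sums, built in linear time, provide sampling access in $O(\log n)$ time per query. Apply Theorem~\ref{thm:main} with error $\eps q^{-r}$.
\end{proof}

For Theorem~\ref{thm:graphs}, we need to track several objectives at once. Suppose the payoffs take values in $[0,1]^m$. The \emph{profile} $\Pi$ of the instance is the set of vectors $\sum_cw_cf_c(x)$ over all assignments $x$. It need not be close to convex, because a few variables may be very heavy.

\begin{lemma}\label{lem:profile}
Suppose $\dist_k\le\eps$. In time depending only on $q,r,k,m,\eps$, one can compute a finite set that, with probability at least $4/5$, is within Hausdorff distance $14\eps$ of $\Pi$.
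\end{lemma}

\begin{proof}
Let $\theta=\eps^2\rho\delta/m$. A random constraint contains a given variable $v$ with probability $d(v)$, and at most $r/\theta$ variables have $d(v)\ge\theta$. Let $X_0$ be the union of the scopes of $\lceil\theta^{-1}\ln(10r/\theta)\rceil$ random constraints. With probability at least $9/10$, it contains all these variables, and we assume that it does. For $\xi\in[q]^{X_0}$, let $\Pi_\xi$ be the profile obtained by hard-wiring $\xi$ into the payoffs. Then $\Pi=\bigcup_\xi\Pi_\xi$.

{\bf Each $\Pi_\xi$ is nearly convex.} Take the forest of Theorem~\ref{thm:visible}. A \emph{group} is the subtree of a variable $v\notin X_0$ whose proper ancestors all lie in $X_0$. The groups are disjoint and cover the variables outside $X_0$. By (iii) and \eqref{eq:rev}, a child $u$ of $v$ has $\rho\,d(u)\le d(v)K(v,u)$. Summing (iv) over the children, the constraints in the group have weight at most $d(v)/(\rho\delta)\le\eps^2/m$. By (i), the scope of an intact constraint consists of its ancestors. So its variables outside $X_0$ all lie in the same group as the constraint.

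Take any distribution on assignments, and sample from it independently for each group. Every intact constraint keeps its expected payoff. Each coordinate of the total payoff of the intact constraints has variance at most $\eps^2/(4m)$. By Chebyshev's inequality, some outcome has all $m$ coordinates within $\eps$ of their means. The other constraints have weight at most $2\eps$. So every point of the convex hull of $\Pi_\xi$ is within $3\eps$ of $\Pi_\xi$.

{\bf Finding the hull.} Let $s(y)=\max_{z\in\Pi_\xi}\langle y,z\rangle$. For each $y$ in an $\eps$-net (in the $\ell_1$ norm) of the $\ell_1$ unit ball, apply Theorem~\ref{thm:robust} to the payoffs $(1+\langle y,f_c\rangle)/2$. This gives an estimate $\widehat s(y)=s(y)\pm4\eps$. We make all estimates, for all $\xi$, correct together with probability $9/10$.

Output each point $z$ of the $\eps$-grid in $[0,1]^m$ that satisfies $\langle y,z\rangle\le\widehat s(y)+5\eps$ throughout the net. Every point of $\Pi_\xi$ is within $\eps$ of such a grid point. Conversely, an output point satisfies $\langle y,z\rangle\le s(y)+11\eps$ on the whole ball. By duality it is within $11\eps$ of the hull, and so within $14\eps$ of $\Pi_\xi$.
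\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Create one constraint for every vertex and one for every edge, all of equal weight. The vector payoff of a vertex indicates its part, and that of an edge indicates the parts of its endpoints. The profile is the set of statistics scaled by $n/(n+|E|)$. Degree and neighbor queries let us sample a constraint at a given variable exactly. It remains to sample a uniform constraint and to estimate the scale.

In any subgraph of $G$, a random set $Y$ with parameter $1/4$ spares at least half of the edges in expectation. So the subgraph has at most $\alpha=2\kappa(1/4)$ times as many edges as vertices. Fix an integer $\Delta$, and call a vertex \emph{heavy} if its degree exceeds $\Delta$. There are at most $2\alpha n/\Delta$ heavy vertices, and at most $2\alpha^2n/\Delta$ edges between them.

Pick a uniform vertex $v$ and a uniform $j\in\{0,\dots,\Delta\}$. If $j=0$, return the constraint of $v$. If $v$ is not heavy and has a $j$th neighbor $u$ that is heavy or satisfies $u>v$, return the edge $uv$. Otherwise, the attempt fails. Each constraint is returned with probability exactly $1/(n(\Delta+1))$, except for the edges between heavy vertices, which are never returned.

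So a successful attempt is within total variation distance $2\alpha^2/\Delta$ of uniform. The success probability, multiplied by $\Delta+1$, is within $2\alpha^2/\Delta$ of $(n+|E|)/n\in[1,1+\alpha]$. Apply Lemma~\ref{lem:profile} with error a small multiple of $\eps/(1+\alpha)$, and with $k$ chosen from $\kappa$ as before. It uses constantly many samples. Hence a large enough constant $\Delta$ and constantly many attempts supply all samples and the scale, with an extra failure probability of at most $1/10$.

Max-Cut and the distance to $q$-colorability can be read from the statistics. For bisection, the larger side of a cut has at least $n/4$ vertices of degree at most $8\alpha$. So a cut whose sides differ by $O(\eps n)$ vertices can be balanced while changing $O(\alpha\eps n)$ edges. Rescaling $\eps$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sketch}]
RWZ prove that these digraphs are \emph{size-pliable} \cite{RWZ23}. This means that for every $\eta>0$ there is an $s$ such that each $G$ has a weighted digraph $H$ on at most $s$ vertices (loops allowed) with
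\[ e^{-\eta}\opt(G,C)\le\opt(H,C)\le e^{\eta}\opt(G,C)\quad\text{for all }C. \]
Write $\Delta(G,H)=\sup_C|\opt(G,C)-\opt(H,C)|$. By rounding weights, we obtain a finite family $\mathcal H$ such that every input $G$ has some $H^*\in\mathcal H$ with $\Delta(G,H^*)\le\eps$.

For each pair in $\mathcal H$ at distance more than $4\eps$, fix a matrix on which their optima differ by more than $4\eps$. The family and the matrices depend only on $\cG$ and $\eps$, and are built into the algorithm. Use Theorem~\ref{thm:main} to estimate $\opt(G,C)$ to within $\eps$ for all these matrices. Output any $H\in\mathcal H$ that matches every estimate to within $2\eps$. The digraph $H^*$ qualifies. Any $H$ that qualifies has $\Delta(H,H^*)\le4\eps$, and so $\Delta(G,H)\le5\eps$. Now rescale $\eps$.
\end{proof}

\section{The lower bound for isomorphism}\label{sec:iso}

Isomorphism is sensitive to the actual sizes of the degrees. We use this to store a codeword around a single vertex, in a way that survives edge modifications.

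\begin{proof}[Proof of Theorem~\ref{thm:iso}]
Let $b$ be large and $L=2^{2b+2}$. By the Gilbert-Varshamov bound, there is a code in $\{0,1\}^b$ with minimum distance at least $b/4$ and an even number $s=2^{\Omega(b)}$ of words.

The \emph{gadget} of a word $x$ has one \emph{root}. For each $i\in[b]$, put $m_i=2^{2i+x_i+1}$ and add $L/m_i$ \emph{hubs}. Join each of these hubs to the root by $m_i$ paths of length two, with new middle vertices. The $L$ paths created for $i$ form the $i$th \emph{bundle}. Pad the gadget with isolated vertices to a total of $2bL$ vertices.

The gadget consists of graphs $K_{2,m}$ glued at one vertex, so it is series-parallel. Over all gadgets, the nonzero degrees are $2$ for middle vertices, powers of two in $[8,L]$ for hubs, and $bL$ for roots. Distinct values differ by a factor of at least two, and the degree of a hub determines both $i$ and $x_i$.

Let $G_0$ be the disjoint union of one gadget for every codeword. For a set $S$ of $s/2$ codewords, let $G_S$ consist of two gadgets for every word in $S$. Both graphs have $n=2bLs=2^{O(b)}$ vertices, so $s=n^{\Omega(1)}$.

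{\bf The graphs are far apart.} Identify the two vertex sets by any bijection, and suppose the edge sets differ in $\Gamma$ pairs. Call a vertex \emph{stable} if the number of these pairs containing it is less than half its degree in $G_0$. A stable vertex has the same degree in both graphs, and a stable middle vertex has the same two neighbors. The degrees in $G_0$ of the unstable vertices sum to at most $4\Gamma$. So at most $4\Gamma$ bundle paths of $G_0$ contain an unstable vertex.

Consider the gadget in $G_0$ of a word $x\notin S$, with root $u$. Suppose its $i$th bundle has a path of three stable vertices. Then $u$ is the root of a gadget of $G_S$, for some word $y\in S$ determined by $u$. The path shows that this gadget has a hub of degree $m_i$, so $y_i=x_i$. Since $y\ne x$, at least $b/4$ bundles have no such path. Therefore $4\Gamma\ge(s/2)(b/4)L=n/16$, and $\Gamma\ge n/64$.

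{\bf The graphs are hard to distinguish.} Split $[n]$ into $s$ blocks of size $2bL$. Place the gadgets of $G_0$, or those of $G_S$ for a uniformly random $S$, into the blocks in a uniformly random order. We let each query reveal the entire word in the one or two blocks it touches.

By symmetry, the distribution of the sequence of revealed words does not depend on which new blocks the algorithm chooses. For $G_0$, it is a uniform sequence of distinct codewords. For $G_S$, it has this same distribution conditioned on no word being repeated. Within $Q$ queries, a word is repeated with probability $O(Q^2/s)$. So distinguishing the two cases requires $Q=\Omega(\sqrt s)=n^{\Omega(1)}$.
\end{proof}

\end{document}
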